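\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}
\def\Autz{\mathrm{Aut}^\circ}\def\Bir{\mathrm{Bir}}\def\Pic{\mathrm{Pic}}
\def\Hom{\mathrm{Hom}}\def\Lie{\operatorname{Lie}}
\def\aff{\mathrm{aff}}\def\ant{\mathrm{ant}}
\def\AA{\mathbb{A}}\def\PP{\mathbb{P}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
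\def\Gm{\mathbb{G}_m}\def\Ga{\mathbb{G}_a}
\def\kk{\mathbf{k}}\def\O{\mathcal{O}}\def\AAA{\mathcal{A}}\def\E{\mathcal{E}}
\def\dd{\mathfrak{d}}\def\g{\mathfrak{g}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Maximal connected algebraic groups of birational transformations in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every variety $X$, we classify the maximal connected algebraic subgroups of $\Bir(X)$ of \emph{toric type}. This class contains all the solvable maximal subgroups, and extends Demazure's subgroups of maximal rank to non-rational varieties. We also prove that, for $n$ large, no algorithm decides whether a connected algebraic subgroup of $\Bir(\PP^n)$, or of $\Bir(C\times\PP^n)$ for a curve $C$, is contained in a maximal one. The ground field is algebraically closed of characteristic zero.
\end{abstract}
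\maketitle
\tableofcontents

\section{Introduction}

The maximal connected algebraic subgroups of $\Bir(\PP^n)$ are known for $n\leq 3$, by work of Enriques, Fano and Umemura; see \cite{Umemura,BFT}. For non-rational varieties, Fong treated surfaces \cite{Fong} and $\PP^1$-bundles over ruled surfaces \cite{Fong23}. Fong and Zimmermann then treated $\Bir(C\times\PP^2)$, where $C$ is a curve of positive genus \cite{FZ}. These classifications go through the Mori fiber spaces of dimension at most three one by one. In arbitrary dimension, the basic result is Demazure's description of the subgroups of $\Bir(\PP^n)$ of rank $n$ \cite{Demazure}.

A connected algebraic subgroup is \emph{bounded} if it lies in a maximal one, and \emph{unbounded} otherwise. Unbounded subgroups exist in $\Bir(C\times\PP^n)$ for $n\geq1$ \cite{Fong,FongZikas}, and in $\Bir(\PP^n)$ for $n\geq 4$ \cite{FFZ,Kollar}. So there are two problems: to find the maximal subgroups, and to recognize the bounded ones. In this article we solve the first problem in every dimension for a large class of groups, and we show that the second has no algorithmic solution.

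\medskip
\emph{The field $\kk$ is algebraically closed of characteristic zero, and varieties are irreducible. ``Maximal'' always means maximal among connected algebraic subgroups.}

\subsection{Groups of toric type}

A connected algebraic group can be written as $G=G_\ant G_\aff$, where $G_\aff$ is its largest connected affine subgroup and $G_\ant$ is its largest anti-affine subgroup. The latter is central; see \cite{BSU}.

\begin{definition}
Let $G\subset\Bir(X)$ be a connected algebraic subgroup, and let $T$ be a maximal torus of $G_\aff$. We say that $G$ is \emph{of toric type} if $G$ and its commutative subgroup $G_\ant T$ have the same invariant rational functions.
\end{definition}

This holds for the groups studied by Demazure, for all maximal subgroups on surfaces, and for all the relatively maximal groups listed in \cite{Fong23}. We construct models as follows.

\begin{definition}\label{def:datum}
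A \emph{datum} $\dd=(Z,Y,(n_i,\nu_i)_{1\leq i\leq s})$, where $s\geq0$, consists of:
\begin{itemize}
\item a connected commutative algebraic group $Z$ such that $Z/Z_\ant$ is a torus;
\item a variety $Y$ with a generically free action of $Z$;
\item integers $n_i\geq1$ and cocharacters $\nu_i\colon\Gm\to Z$.
\end{itemize}
Data are considered up to isomorphisms of $Z$, equivariant birational maps of $Y$, and permutations of the indices. We embed $\Gm^s$ in $Z\times\prod_i\GL_{n_i}$ by $t\mapsto(\prod_i\nu_i(t_i)^{-1},t_1,\dots,t_s)$, and set
\[
X_\dd=\Big(Y\times\prod_i(\AA^{n_i}\setminus\{0\})\Big)\Big/\Gm^s,\qquad
L_\dd=\Big(Z\times\prod_i\GL_{n_i}\Big)\Big/\Gm^s .
\]
Thus $X_\dd$ is a Zariski locally trivial bundle with fiber $Y$ over $\prod_i\PP^{n_i-1}$, and $L_\dd$ acts faithfully on it.

A character $\lambda$ of $Z$ is \emph{non-negative} if $\pr{\nu_i}{\lambda}\geq0$ for all $i$. It is a \emph{root of index $j$} if $\pr{\nu_j}{\lambda}=-1$ and $\pr{\nu_i}{\lambda}\geq0$ for $i\neq j$. It is \emph{primitive} if $\pr{\nu}{\lambda}=1$ for some cocharacter $\nu$ of $Z$.
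\end{definition}

\begin{definition}\label{def:admissible}
A datum is \emph{admissible} if it is of at least one of the following types.
\begin{enumerate}
\item[(I)] We have $Y=Z$. The only non-negative character is $0$, each $j$ with $n_j=1$ is the index of a root, and no two roots are opposite.
\item[(II)] The group $Z$ is an extension of an abelian variety $A$ by a torus $T_Z$, and $A$ is maximal in $\Bir(Y/T_Z)$. All $n_i$ are at least $2$, there is no root, and no non-negative character is primitive.
\end{enumerate}
In type (II) we set $G_\dd=L_\dd$. In type (I), $G_\dd$ is generated by $L_\dd$ and the transformations
\[
(y,x_1,\dots,x_s)\longmapsto(y,x_1,\dots,x_j+\lambda(y)P(x),\dots,x_s).
\]
Here $\lambda$ is a root of index $j$, and $P$ is an $\AA^{n_j}$-valued polynomial in the vectors $x_i$, $i\neq j$, which is homogeneous of degree $\pr{\nu_i}{\lambda}$ in $x_i$.
\end{definition}

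\subsection{The main results}

\begin{theoremA}\label{thmA}
The following hold.
\begin{enumerate}
\item For every admissible datum $\dd$, the group $G_\dd$ is a maximal connected algebraic subgroup of $\Bir(X_\dd)$, of toric type.
\item Let $X$ be any variety, and let $G\subset\Bir(X)$ be maximal and of toric type. There is a unique admissible datum $\dd$ such that some birational map $X\dashrightarrow X_\dd$ conjugates $G$ to $G_\dd$.
\item Every solvable maximal subgroup of $\Bir(X)$ is commutative and of toric type. These subgroups correspond to the admissible data with $s=0$.
\end{enumerate}
\end{theoremA}

Only one condition in Definition \ref{def:admissible} is not combinatorial, namely the maximality of $A$. It cannot be avoided, since the trivial group is of toric type. It holds automatically if $Y=Z$, that is, if $G_\dd$ has a dense orbit. If $B=Y/T_Z$ is not uniruled, it says that $A$ is the abelian variety $\Bir^\circ(B)$ of \cite{Hanamura}. Moreover, the characters of $Z$ form the kernel of the homomorphism $\Hom(T_Z,\Gm)\to\Pic^0(A)$ that defines the extension \cite[Chapter VII]{Serre}. Hence, for every non-uniruled $B$ and every $n$, Theorem \ref{thmA} lists the maximal subgroups of rank $n$ of $\Bir(B\times\PP^n)$ in terms of integer vectors and extensions of $\Bir^\circ(B)$.

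Our second result concerns boundedness. The variety $B$ below may be a point, or a curve of positive genus.

\begin{theoremA}\label{thmB}
There exists $n_0$ with the following property. For each $n\geq n_0$, there is a computable sequence $(G_c)_{c\in\mathbb N}$ of connected linear algebraic subgroups of $\Bir(\PP^n)$, all isomorphic and given by rational formulas over $\QQ$, such that for every non-uniruled variety $B$ the set
\[
\{c\in\mathbb N\mid G_c\text{ is bounded in }\Bir(B\times\PP^n)\}
\]
is not recursive.
\end{theoremA}

The maximality of $A$ can depend on arithmetic. Projectivized stable bundles of ranks two and three on an elliptic curve have maximal automorphism groups \cite{Fong,FZ}. In arbitrary rank we obtain:

\begin{theoremA}\label{thmC}
Let $\E$ be a simple semi-homogeneous vector bundle of rank $r\geq2$ on an abelian variety, for instance a stable bundle on an elliptic curve. Then $\Autz(\PP(\E))$ is maximal if and only if $r$ is a prime power.
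\end{theoremA}

Most of the threefolds in \cite{Fong23} are fiber products of two ruled surfaces. We can now treat any number of factors. We denote by $\AAA_0$ and $\AAA_1$ the indecomposable ruled surfaces over an elliptic curve, of even and odd degree respectively.

\begin{corollaryA}\label{corD}
Let $C$ be an elliptic curve. Let $X$ be the fiber product over $C$ of any number of copies of $C\times\PP^1$, of $a$ copies of $\AAA_0$, of $b$ copies of $\AAA_1$, and of surfaces $\PP(\O_C\oplus\O_C(D_i))$ with $D_i\in\Pic^0(C)\setminus\{0\}$. Then $\Autz(X)$ is maximal exactly in the following cases:
\begin{enumerate}
\item $(a,b)=(0,0)$, and $\sum c_iD_i\neq0$ for every primitive integer vector $(c_i)$;
\item $(a,b)=(0,1)$, and $2\sum c_iD_i\neq0$ for every primitive integer vector $(c_i)$;
\item $(a,b)=(1,0)$, and the $D_i$ are linearly independent over $\ZZ$.
\end{enumerate}
\end{corollaryA}

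We do not classify the maximal subgroups that are not of toric type. We also leave open whether maximality itself is decidable.

\subsection{Plan of the article}

We do not use the Minimal Model Program. Section \ref{sec:prelim} contains general lemmas and treats solvable groups. Section \ref{sec:roots} attaches a datum to a group of toric type, by adapting Demazure's calculus of roots to groups that need not be linear or have a dense orbit. Sections \ref{sec:red} and \ref{sec:nonred} decide maximality when $G_\aff$ is reductive and when it is not. Section \ref{sec:undec} relates boundedness to Hilbert's tenth problem; the only earlier result it uses is Lemma \ref{lem:multiply}. The main results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

By Weil's regularization theorem, we may assume that a given connected algebraic subgroup $G\subset\Bir(X)$ acts regularly on a smooth variety $X$. Quotients $X/G$ are rational quotients. We view $\g=\Lie G$ as a space of rational vector fields, and we write $R_u(G)$ for the unipotent radical of $G_\aff$. Characters and cocharacters are written additively, and $\partial_\rho$ is the vector field of a cocharacter $\rho$.

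A faithful action of a commutative group with a dense orbit is generically free. So is a faithful action of a semi-abelian variety, because every non-trivial stabilizer contains one of the countably many elements of prime order. Finally, $G/G_\aff$ acts on the Albanese variety of $X$ with finite kernel \cite{Matsumura}.

\subsection{Enlarging a normal vector group}

A rational function is \emph{$G$-finite} if it lies in a finite-dimensional rational $G$-submodule of $\kk(X)$. The next construction is the one behind the unbounded subgroups of \cite{Fong,FongZikas,FFZ,Kollar}.

\begin{lemma}\label{lem:multiply}
Let $V\neq0$ be a normal vector subgroup of $G\subset\Bir(X)$. If some non-constant $G$-finite function is $V$-invariant, then $G$ is not maximal. In particular, a maximal $G$ with $R_u(G)\neq1$ has a dense orbit.
\end{lemma}

\begin{proof}
Let $F_e\subset\kk(X)^V$ be spanned by the products of at most $e$ translates of the given function. The vector group $F_e\otimes V$ acts rationally, with $\sum f_i\otimes v_i$ sending $x$ to $(\sum f_i(x)v_i)\cdot x$. The image of $(F_e\otimes V)\rtimes G$ in $\Bir(X)$ contains $G$. Its dimension is at least $\dim F_e$, which tends to infinity with $e$. For the last assertion, take for $V$ the center of $R_u(G)$ and use a $G$-invariant function.
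\end{proof}

\begin{proposition}\label{prop:solvable}
A solvable maximal subgroup $G$ is either semi-abelian, or anti-affine with a dense orbit.
\end{proposition}

\begin{proof}
If $R_u(G)=1$, then $G$ is semi-abelian. Otherwise $G$ has a dense orbit $\Omega$ and, by the Lie--Kolchin theorem, a normal subgroup $V\simeq\Ga$. The variety $\Omega/VG_\ant$ is homogeneous under a connected solvable linear group, so it is affine. Its regular functions are $G$-finite, so it is a point by Lemma \ref{lem:multiply}. Thus the commutative group $VG_\ant$ acts simply transitively on $\Omega$.

Suppose that $V\not\subset G_\ant$. Then $\Omega\simeq\AA^1\times G_\ant$, and the stabilizer of the origin acts by scaling the first factor. So $G\subsetneq\PGL_2\times G_\ant$, a contradiction. Hence the central subgroup $G_\ant$ is transitive, and $G=G_\ant$.
\end{proof}

\subsection{Additive groups normalized by a commutative group}

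We consider subgroups $Q\subset\Bir(X)$ satisfying the following condition:
\begin{enumerate}
\item[$(\ast)$] $Q$ is connected and commutative, $Q/Q_\ant$ is a torus, and $Q$ is semi-abelian or has a dense orbit.
\end{enumerate}
We write $Q_\aff=T\times U$, with $T$ a torus and $U$ a vector group, and we set $M=\Hom(Q,\Gm)$. As $Q=Q_\ant T$, the group $M$ embeds in the character lattice of $T$. A function $f$ has \emph{weight} $m\in M$ if $f(qx)=m(q)f(x)$.

\begin{lemma}\label{lem:additive}
Let $Q$ satisfy $(\ast)$, and let $\delta$ generate a subgroup $V\simeq\Ga$ of $\Bir(X)$ normalized by $Q$. Then one of the following holds.
\begin{enumerate}
\item $\delta=f\xi$, with $f\in\kk(X)$ and $\xi\in\Lie U$.
\item $\delta=w^{-1}\partial_\rho$, where $\rho$ is a rational $\Gm$-action commuting with $Q$, and $w$ is an eigenfunction of $Q$ that has weight $1$ for $\rho$.
\end{enumerate}
\end{lemma}

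\begin{proof}
After shrinking $X$, the map $X\to X'=X/V$ is a $Q$-equivariant $V$-torsor. Let $Q_0$ be the kernel of the action of $Q$ on $X'$. It acts faithfully on a general fiber by affine transformations, so it is either $\Ga$ or diagonalizable. If $Q_0\simeq\Ga$, its orbits are those of $V$, and (1) holds.

Otherwise $X\to X'$ has a $Q$-invariant rational section. Indeed, if $Q_0\neq1$, take its unique fixed point in each general fiber. If $Q_0=1$, then $Q$ acts generically freely on $X'$. The generic fiber of $X/Q\to X'/Q$ is then a form of $\AA^1$, and we pull back one of its rational points.

Let $w$ be the function with $\delta w=1$ that vanishes on this section. It is an eigenfunction of $Q$, and $\kk(X)=\kk(X')(w)$. Let $\rho$ scale $w$ and fix $\kk(X')$. This gives (2).
\end{proof}

We call $Q$ \emph{saturated} if it is maximal among the connected commutative algebraic subgroups of $\Bir(X)$. This holds whenever $Q$ has a dense orbit, since $Q$ is then its own centralizer.

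\begin{lemma}\label{lem:saturated}
Let $Q\subset\Bir(X)$ be semi-abelian, with maximal torus $T$. Then $Q$ is saturated if and only if $A=Q/T$ is maximal in $\Bir(X/T)$.
\end{lemma}

\begin{proof}
Assume that $A$ is maximal, and let $Q'\supset Q$ be connected and commutative. Then $Q'=QN$, where $N$ is the neutral component of the kernel of the action of $Q'$ on $X/T$. On a general $T$-orbit, $N$ acts through a homomorphism $N\to T$. Such homomorphisms do not vary in families, so $N=T$ and $Q'=Q$.

For the converse, we first note that for any subtorus $T$ of a semi-abelian variety $Q'$, and any field $K\supset\kk$, the map
\begin{equation}\label{eq:H1}
\mathrm H^1(K,Q')\longrightarrow\mathrm H^1(K,Q'/T)
\end{equation}
is bijective. It is injective by Hilbert's Theorem 90. Every class on the right is torsion, so it comes from a finite subgroup of $Q'/T$. This subgroup lifts to $Q'$ because $T(\kk)$ is divisible, which gives surjectivity.

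Now suppose that $A$ is not maximal. It is central in every connected algebraic overgroup. So it lies in a larger abelian variety, or commutes with a subgroup $\Gm$ or $\Ga$. By Lemma \ref{lem:additive}, it lies in a larger group $A'$ that is an abelian variety or equals $A\times\Gm$. The extension $Q$ is the restriction of an extension $Q'$ of $A'$ by $T$; in the first case, use that $\Pic^0(A')\to\Pic^0(A)$ is surjective. By \eqref{eq:H1} for $Q'$, there is a generically free $Q'$-variety $X'$ such that $X'/T$ is $A'$-birational to $X/T$. By \eqref{eq:H1} for $Q$, the varieties $X'$ and $X$ are $Q$-birational. So $Q$ is not saturated.
\end{proof}

\section{Reduction step: from a group to a datum}\label{sec:roots}

In this section, $Q\subset G\subset\Bir(X)$ are connected algebraic groups, $Q$ satisfies $(\ast)$, and we assume one of the following:
\begin{enumerate}
\item[(a)] $Q$ is saturated;
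\item[(b)] $G$ is of toric type, $G_\aff$ is reductive with maximal torus $T$, and $Q=G_\ant T$.
\end{enumerate}
The group $Q$ acts on $\g$ through the torus $Q/Q_\ant$, so $\g=\bigoplus_{m\in M}\g_m$. If $f,f'$ have weights $m,m'$ and $\xi,\xi'\in\Lie Q$, then
\begin{equation}\label{eq:bracket}
[f\xi,f'\xi']=ff'\big(dm'(\xi)\,\xi'-dm(\xi')\,\xi\big).
\end{equation}

\begin{proposition}\label{prop:rays}
We have $\g_0=\Lie Q$, and the following hold.
\begin{enumerate}
\item Let $m\neq0$ and $0\neq\delta\in\g_m$. Then $\delta=f\xi$ with $f$ of weight $m$, where either $\xi\in\Lie U$, or $\xi=\partial_\rho$ for a unique cocharacter $\rho$ of $T$ with $\pr{\rho}{m}=-1$. In the second case we call $\rho$ the \emph{ray} of $\delta$, and a \emph{ray of $G$}.
\item For $\delta$ as in {\rm(1)}, every ray $\rho$ of $G$ that is not the ray of $\delta$ satisfies $\pr{\rho}{m}\geq0$.
\end{enumerate}
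\end{proposition}

\begin{proof}
The equality $\g_0=\Lie Q$ is clear in case (b). In case (a), $Q$ contains $G_\ant$ and every one-dimensional connected linear subgroup of its centralizer in $G$. These groups generate the neutral component of the centralizer.

(1): The field $\delta$ lies in $\Lie G_\aff$ and is scaled non-trivially by $T$, so it generates a group $\Ga$. Apply Lemma \ref{lem:additive}. It remains to see that the action $\rho$ given there lies in $Q$. In case (a), this is saturation. In case (b), $\rho$ fixes $\kk(X)^G=\kk(X)^Q$. The semi-abelian varieties $Q$ and $Q\rho(\Gm)$ then act generically freely with the same invariants, so they are equal.

(2): Let $\delta'=f'\partial_\rho$ be a weight vector with ray $\rho$, and suppose that $e=\pr{\rho}{m}<0$. The ray of $\delta$, if any, is not $\pm\rho$. So $\xi$ and $\partial_\rho$ are linearly independent over $\kk(X)$. By \eqref{eq:bracket},
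\[
(\operatorname{ad}\delta')^h(\delta)\equiv e(e-1)\cdots(e-h+1)\,f'^hf\,\xi\pmod{\kk(X)\partial_\rho}.
\]
This is never zero, which contradicts the nilpotency of $\operatorname{ad}\delta'$.
\end{proof}

Given a datum $\dd$, we write $x_{i1},\dots,x_{in_i}$ for the coordinates on $\AA^{n_i}$, and $\rho_{ia}$ for the cocharacter of $L_\dd$ that scales $x_{ia}$. Then $\sum_a\rho_{ia}=\nu_i$. We set
\[
Q_\dd=Z\times\prod_{i,\,a\geq2}\rho_{ia}(\Gm)\subset L_\dd .
\]
A character $m$ of $Q_\dd$ amounts to a character $\lambda=m|_Z$ of $Z$ together with integers $\pr{\rho_{ia}}{m}$, subject only to
\begin{equation}\label{eq:sum}
\textstyle\sum_a\pr{\rho_{ia}}{m}=\pr{\nu_i}{\lambda}.
\end{equation}

\begin{proposition}\label{prop:levi}
Let $L$ be the product of $Q$ and a Levi subgroup of $G_\aff$ containing $T$. There are a datum $\dd$ and a birational map $X\dashrightarrow X_\dd$ that identify $L$ with $L_\dd$, $Q$ with $Q_\dd$, and the rays of $G$ with the $\rho_{ia}$, which are pairwise distinct. If $G=L$, then all $n_i\geq2$. If $Q$ has a dense orbit, then $Y=Z$. The datum depends only on the conjugacy class of $G$.
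\end{proposition}

\begin{proof}
As $\g_0=\Lie Q$, the torus $T$ is maximal and $Q=G_\ant T$. Let $\alpha\in M$ be a root of the Levi subgroup, with root vector $\delta_\alpha$. The bracket $[\delta_\alpha,\delta_{-\alpha}]$ is not in $\Lie U$. So by \eqref{eq:bracket}, $\delta_\alpha=f_\alpha\partial_{\rho_\alpha}$ has a ray $\rho_\alpha$. We have $\rho_\alpha\neq\rho_{-\alpha}$, since they take the values $-1$ and $1$ on $\alpha$. Every other ray of $G$ vanishes on $\alpha$, by Proposition \ref{prop:rays}(2) applied to $\pm\alpha$. Moreover,
\[
[\delta_\alpha,\delta_{-\alpha}]=f_\alpha f_{-\alpha}(\partial_{\rho_{-\alpha}}-\partial_{\rho_\alpha}).
\]
So $f_\alpha f_{-\alpha}$ is constant, and the coroot of $\alpha$ is $\rho_{-\alpha}-\rho_\alpha$. In particular, the pair $(\rho_\alpha,\rho_{-\alpha})$ determines $\alpha$.

Say that two rays are related if they are equal or form such a pair. Suppose that $\alpha$ and $\beta$ have pairs $(\rho,\rho')$ and $(\rho',\rho'')$, with $\rho''\neq\rho$. Then $[\delta_\alpha,\delta_\beta]=-f_\alpha f_\beta\partial_\rho$, so $\alpha+\beta$ is a root with pair $(\rho,\rho'')$. Hence we have an equivalence relation. Write its classes as $\{\rho_{i1},\dots,\rho_{in_i}\}$. For $a\geq2$, let $\alpha_{ia}$ be the root with pair $(\rho_{i1},\rho_{ia})$, and set $u_{ia}=f_{\alpha_{ia}}$.

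For $a\geq2$, the $\alpha_{ia}$ and the $\rho_{ia}$ are dual families. So $Q=Z\times T_1$, where $Z=\bigcap\ker\alpha_{ia}$ and $T_1=\prod_{a\geq2}\rho_{ia}(\Gm)$. Setting $Y=X/T_1$, we get $\kk(X)=\kk(Y)(u_{ia})$, and $Z$ fixes the $u_{ia}$. Each $\nu_i=\sum_a\rho_{ia}$ is a cocharacter of $Z$. This defines $\dd$.

We identify $X$ with the chart $\{x_{11}=\dots=x_{s1}=1\}$ of $X_\dd$ by $u_{ia}=x_{ia}/x_{i1}$. This matches $Z$ and all the $\rho_{ia}$. Up to scalars, it sends $\delta_{\alpha_{ia}}$ to $x_{ia}\partial/\partial x_{i1}$ and $\delta_{-\alpha_{ia}}$ to $x_{i1}\partial/\partial x_{ia}$. Together with $\Lie Q$, these fields generate both $\Lie L$ and $\Lie L_\dd$. So $L=L_\dd$.

The pair $(L,T)$ is unique up to conjugation in $G$. The Weyl group of $L$ centralizes $Z$ and permutes the rays of each class arbitrarily. So $\dd$ is independent of the choices made.
\end{proof}

\section{Maximal subgroups with reductive affine part}\label{sec:red}

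\begin{proposition}\label{prop:typeII}
Let $\dd$ be a datum with $Z$ semi-abelian and all $n_i\geq2$. Then $L_\dd$ is maximal if and only if $\dd$ is of type {\rm(II)}.
\end{proposition}

\begin{proof}
Assume that $L_\dd$ is maximal. A connected commutative group $Z'\supsetneq Z$ in $\Bir(Y)$ would act on $X_\dd$, commute with $L_\dd$, and enlarge it. So $A$ is maximal by Lemma \ref{lem:saturated}.

By Hilbert's Theorem 90, every character $\lambda$ of $Z$ is the weight of some $f_\lambda\in\kk(Y)^*$. If $\lambda$ is a root of index $j$, the maps $x_j\mapsto x_j+f_\lambda(y)P(x)$, with $P$ as in Definition \ref{def:admissible}, form a non-trivial vector group normalized by $L_\dd$.

Suppose now that $\lambda$ is non-negative and primitive, and choose $\nu$ with $\pr{\nu}{\lambda}=-1$. Consider the fields $f_\lambda P\partial_\nu$, where $P$ is a polynomial of degree $\pr{\nu_i}{\lambda}$ in each $x_i$. Fix such a polynomial $P_0\neq0$ and set $w=1/(f_\lambda P_0)$. Then $\kk(X_\dd)=\kk(X_\dd)^\nu(w)$, and our fields are $(P/P_0)\,\partial/\partial w$. They again generate a non-trivial vector group normalized by $L_\dd$. In both cases, maximality forces this vector group into $R_u(L_\dd)=1$, a contradiction. So $\dd$ is of type (II).

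Conversely, let $\dd$ be of type (II), and let $G\supset L_\dd$ be connected and algebraic. The quotient of $X_\dd$ by the maximal torus of $Q=Q_\dd$ is $Y/T_Z$. So $Q$ is saturated by Lemma \ref{lem:saturated}, and Proposition \ref{prop:rays} applies. The $\rho_{ia}$ are rays of $G$. Let $0\neq\delta\in\g_m$, with $m\neq0$ and with ray $\rho$, and set $\lambda=m|_Z$.

Suppose that $\rho$ is none of the $\rho_{ia}$. By Proposition \ref{prop:rays}(2), $\rho$ vanishes on the roots of the groups $\GL_{n_i}$, so it is a cocharacter of $Z$. By the same proposition and \eqref{eq:sum}, $\lambda$ is non-negative. It is primitive because $\pr{\rho}{\lambda}=-1$. This is excluded, so the $\rho_{ia}$ are the only rays of $G$.

Write $\rho=\rho_{ja}$. Then $m$ is non-negative on all other rays. As $\lambda$ is not a root, \eqref{eq:sum} gives some $b\neq a$ with $e=\pr{\rho_{jb}}{m}>0$. Let $\delta'=x_{ja}\partial/\partial x_{jb}=f'\partial_{\rho_{jb}}$, of weight $\alpha$, and write $\delta=f\partial_{\rho_{ja}}$. Then
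\[
[\delta,\delta']=ff'\partial_\eta,\qquad \eta=\rho_{jb}-e\rho_{ja}.
\]
This bracket is non-zero, because $\pr{\eta}{\alpha}=-1-e$. Its weight $m+\alpha$ is non-negative on every ray of $G$, so $m+\alpha=0$ by Proposition \ref{prop:rays}(1). Thus $ff'$ is constant, and $\delta$ is a multiple of $x_{jb}\partial/\partial x_{ja}$. Hence $G=L_\dd$.
\end{proof}

\section{Maximal subgroups with a unipotent radical}\label{sec:nonred}

In this section, $Q$ satisfies $(\ast)$ and acts on $X=Q$. We write $\chi^m$ for the character $m\in M$ viewed as a function. Given a finite set $\Sigma$ of cocharacters of $Q$, we set
\[
M^+(\Sigma)=\{m\in M\mid\pr{\rho}{m}\geq0\text{ for all }\rho\in\Sigma\}.
\]
A \emph{$\Sigma$-field} is a field $\chi^m\partial_\rho$ such that $\rho\in\Sigma$, $\pr{\rho}{m}=-1$, and $m$ is non-negative on $\Sigma\setminus\{\rho\}$. The first part of the following proof adapts an argument of Cox \cite{Cox}.

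\begin{lemma}\label{lem:GSigma}
Assume that $M^+(\Sigma)=0$. Then $Q$ and the flows of the $\Sigma$-fields generate a connected algebraic subgroup $G(\Sigma)\subset\Bir(Q)$. If every $\rho\in\Sigma$ occurs in some $\Sigma$-field, then $G(\Sigma)$ is maximal, and its Lie algebra is spanned by $\Lie Q$ and the $\Sigma$-fields.
\end{lemma}

\begin{proof}
The rational map $Q\times\AA^\Sigma\dashrightarrow Q$, $(q,x)\mapsto q\prod_\rho\rho(x_\rho)$, is the quotient by an action of $\Gm^\Sigma$. This action grades the algebra $R=\kk[M][x_\rho\mid\rho\in\Sigma]$ by $\ZZ^\Sigma$. The monomials of degree $(e_\rho)$ correspond to the $m\in M$ with $\pr{\rho}{m}\geq-e_\rho$ for all $\rho$. As $M^+(\Sigma)=0$, there are finitely many of them.

So the graded $\kk[M]$-algebra endomorphisms of $R$ form an affine algebraic monoid. Its group of units $H$ is a linear algebraic group, normalized by $Q$. The group $H^\circ\rtimes Q$ acts on $Q\times\AA^\Sigma$ and commutes with $\Gm^\Sigma$, so it acts rationally on $Q$. The flow of a $\Sigma$-field $\chi^m\partial_\rho$ is induced by the one-parameter subgroup
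\[
x_\rho\longmapsto x_\rho+t\,\chi^m(q)\prod_{\rho'\neq\rho}x_{\rho'}^{\pr{\rho'}{m}}
\]
of $H^\circ$. This proves the first assertion.

Under the second assumption, let $G\supset G(\Sigma)$ be connected and algebraic. Every element of $\Sigma$ is a ray of $G$. A non-zero weight $m$ of $\g$ is negative on some $\rho\in\Sigma$. By Proposition \ref{prop:rays}, $\g_m$ is then spanned by the $\Sigma$-field $\chi^m\partial_\rho$. So $G=G(\Sigma)$.
\end{proof}

\begin{proposition}\label{prop:noplus}
Let $G\supset Q$ be maximal with $R_u(G)\neq1$, and let $\Sigma$ be its set of rays. Then $M^+(\Sigma)=0$ and $G=G(\Sigma)$.
\end{proposition}

\begin{proof}
Let $F=\kk[M^+(\Sigma)]\subset\kk(X)$. By Proposition \ref{prop:rays}, every weight vector of $\g$ of non-zero weight preserves $F$ and is locally nilpotent on it. The group $G$ is a finite product of copies of $Q$ and of the corresponding additive subgroups. So all elements of $F$ are $G$-finite.

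Suppose that $F\neq\kk$. The central subgroup $U\subset Q_\ant$ fixes $F$, so $U=0$ by Lemma \ref{lem:multiply}. We use the coordinates of Proposition \ref{prop:levi}. Let $V$ be an irreducible $L$-submodule of the center of $R_u(G)$. It is normal in $G$, so $F^V=\kk$ by Lemma \ref{lem:multiply}.

The space $(F/\kk)^V$ is non-zero and $Q$-stable, so it contains a monomial $\chi^{m_0}$ with $m_0\neq0$. Some weight vector of $\Lie V$ sends $\chi^{m_0}$ to a non-zero constant. Up to a scalar, this vector is $\chi^{-m_0}\partial_\rho$ for some $\rho\in\Sigma$, say $\rho=\rho_{j1}$. By Proposition \ref{prop:rays}, $m_0$ takes the value $1$ on $\rho_{j1}$ and vanishes on the other rays. Set $\lambda_0=m_0|_Z$ and $w_a=\lambda_0(y)x_{ja}$. By irreducibility, $\Lie V$ is spanned by the fields $\lambda_0(y)^{-1}\partial/\partial x_{ja}$. This has two consequences.

First, a monomial of $F$ is the product of a monomial in the $w_a$ and a monomial of $F$ that does not involve $x_j$. The second factor is $V$-invariant, hence constant. So $F=\kk[w_1,\dots,w_{n_j}]$, and the cocharacter $\rho_\infty=-\nu_j$ is negative on $M^+(\Sigma)\setminus\{0\}$.

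Second, a weight vector of $\Lie R_u(G)$ has the form $\lambda(y)P(x)\,\partial/\partial x_{ib}$, with $P$ a monomial. As it commutes with $V$, the monomial $P$ does not involve $x_j$. Hence $\rho_\infty$ is non-negative on its weight. It also vanishes on the weights of $\Lie L$.

Therefore $\Sigma'=\Sigma\cup\{\rho_\infty\}$ satisfies $M^+(\Sigma')=0$, and $G\subset G(\Sigma')$. The $\Sigma'$-field $w_1\partial_{\rho_\infty}$ is not in $\g$, because $\rho_\infty\notin\Sigma$. This contradicts maximality.

So $M^+(\Sigma)=0$. Proposition \ref{prop:rays} now gives $G\subset G(\Sigma)$, and equality follows from maximality.
\end{proof}

\section{Unbounded subgroups and Hilbert's tenth problem}\label{sec:undec}

Throughout this section, $K=\kk(t_1,t_2)$.

\subsection{An undecidable system of quadrics}

Kim and Roush proved that Hilbert's tenth problem over $\mathbb C(t_1,t_2)$ is undecidable \cite{KR}. We need a version for projective schemes. We prove it by their method, which uses the twisted elliptic curves of Denef \cite{Denef}; see also \cite{Eisentraeger}.

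\begin{lemma}\label{lem:H10}
There are integers $\ell,r\geq3$ and a computable sequence, indexed by $c\in\mathbb N$, of systems of $r$ quadratic forms in $\ell$ variables over $\QQ(t_1,t_2)$, such that the set of $c$ for which the system has a non-trivial zero over $K$ is not recursive.
\end{lemma}

\begin{proof}
Let $E/\QQ$ be an elliptic curve in Weierstrass form, without complex multiplication. Let $K'=\kk(E\times E)$, and let $p_1,p_2\in E(K')$ be the projections. Setting $t_i=x(p_i)$ makes $K'/K$ a biquadratic extension. Its Galois group is generated by the negations $\sigma_1,\sigma_2$ of the two factors. For $i=1,2$, there is a quadratic twist $E_i$ of $E$ over $\QQ(t_i)$ with
\[
E_i(K)=\{P\in E(K')\mid\sigma_iP=-P,\ \sigma_{3-i}P=P\}=\ZZ p_i\oplus E[2].
\]

Choose $g\in\QQ(E)$ that has a simple zero $e$ and is a unit at the origin. Let $\mathcal C\subset E\times E\times\PP^2$ be the closure of the conic bundle $g(P)u^2+g(P')v^2=w^2$. Let $P=m_1p_1+m_2p_2$ and $P'=m_1'p_1+m_2'p_2$. We claim that the conic over $(P,P')$ has a $K'$-point if and only if $m_1m_2'=m_2m_1'$.

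If equality holds, $P$ and $P'$ factor through one homomorphism $E\times E\to E$, and Tsen's theorem gives a point. Otherwise $(P,P')$ is an isogeny. Let $\Delta$ be a component of $P^{-1}(e)$. Then $g(P)$ vanishes simply along $\Delta$. The map $P'|_\Delta\colon\Delta\to E$ is \'etale, so $g(P')|_\Delta$ has a simple zero and is not a square. Thus the Brauer class of the conic ramifies along $\Delta$. This proves the claim.

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is a finite system of equations of the forms $z_i=1$, $z_i+z_j=z_h$ and $z_iz_j=z_h$, such that the set of values $c\in\mathbb N$ of $z_0$ on its integer solutions is not recursive. We introduce unknowns $P_i\in E_1(K)$ and $P_i'\in E_2(K)$, and write $2P_i=2z_ip_1$ and $2P_i'=2z_i'p_2$. The linear equations are closed conditions on the $P_i$. The equations $z_i=z_i'$ and $z_iz_j'=z_h$ say that the conics over
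\[
(2P_i+2P_i',\ 2p_1+2p_2)\qquad\text{and}\qquad(2P_h+2P_j',\ 2P_i+2p_2)
\]
have $K'$-points. We add one factor $\mathrm R_{K'/K}(\mathcal C)$ for each such condition, where $\mathrm R$ denotes Weil restriction. We obtain a projective scheme over $\QQ(t_1,t_2)$, with a morphism $P_0$ to $E_1$. Its fiber over $cp_1$ has a $K$-point exactly when the system has a solution with $z_0=c$. These fibers are cut out in a fixed projective space by boundedly many forms of bounded degree. A Veronese embedding makes the forms quadratic.
\end{proof}

\subsection{A family of intersections of quadrics}

We fix quadratic forms $q_1,\dots,q_r$ on $K^\ell$, with $\ell,r\geq3$. On the space of $\ell\times r$ matrices $x=(x_1,\dots,x_r)$, consider the quadratic forms $q_i(x_j)$ and the $2\times2$ minors. Let $F_1,\dots,F_r$ be linear combinations of all these forms with independent coefficients. Denote the coefficients by $a=(a_1,\dots,a_d)$, and set
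\[
\mathcal Y=\{(x,a)\in\PP^{\ell r-1}_K\times\AA^d_K\mid\operatorname{rk}x\geq2,\ F_1(x)=\dots=F_r(x)=0\}.
\]
This is a vector bundle over $\{\operatorname{rk}x\geq2\}$, so it is $K$-rational. It dominates $\AA^d_K$, because the matrices of rank one form a variety of dimension $\ell+r-2<\ell r-1-r$.

\begin{lemma}\label{lem:family}
If the $q_i$ have a common non-trivial zero over $K$, then $\mathcal Y$ is birational over $\AA^d_K$ to $\AA^d_K\times\AA^e_K$ for some $e$. Otherwise, $\mathcal Y\to\AA^d_K$ has no rational section.
\end{lemma}

\begin{proof}
Let $v$ be a common zero. Write $K^\ell=Kv\oplus H$ and $x_j=u_jv+y_j$. Every $F_i$ vanishes when $y=0$, so
\[
F_i(x)=\textstyle\sum_jc_{ij}(a,y)u_j+F_i(y).
\]
Fix $y$ with pairwise linearly independent columns. Given $j$, choose $h\neq j$ and a linear form $\varphi$ with $\varphi(v)=\varphi(y_j)=0$ and $\varphi(y_h)=1$. Then $u_j\varphi(x_h)-u_h\varphi(x_j)$ is a combination of minors, and it equals $u_j$ for our choice of $y$. So $\det(c_{ij})$ is not identically zero. Hence $(x,a)\mapsto([y],a)$ is a birational map from $\mathcal Y$ to $\PP(H^r)\times\AA^d_K$.

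Conversely, a rational section gives a $K(a)$-point of the projective scheme $\{F_1=\dots=F_r=0\}$. By successive specializations, we get a non-trivial solution over $K(b_1,\dots,b_r)$ of
\[
\textstyle\sum_jb_jq_i(x_j)=0,\qquad i=1,\dots,r.
\]
We conclude as in Springer's theorem on valued fields. Use the lexicographic valuation with values in $\ZZ^r$ and residue field $K$. The values $\operatorname{val}(b_j)+2\operatorname{val}(x_j)$, for $x_j\neq0$, are distinct modulo $2$. For the index $j$ with the smallest value, the leading coefficient of $x_j$ is a common zero of the $q_i$.
\end{proof}

\subsection{Reductive groups containing a group of shears}

\begin{lemma}\label{lem:shears}
Let $\kk(X)=F(z)$ with $z$ transcendental over $F\supset\kk$. Let $1,a_1,\dots,a_d\in F$ be linearly independent over $\kk$, where $d\geq1$. Let $V=\Ga^{d+1}$ act by $z\mapsto z+c_0+\sum c_ia_i$. If $V$ lies in a connected reductive group $R\subset\Bir(X)$, then $R$ has a subgroup $N\simeq\Ga^d$ such that $a(u\cdot x)=a(x)+u$ for $u\in N$.
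\end{lemma}

\begin{proof}
We replace $R$ by the normal subgroup generated by $V$, which is semisimple. Let $\Omega=R/H$ be a general orbit. Each simple factor of $R$ acts non-trivially on $\Omega$, so $V$ acts faithfully on it. Hence $1,a_1,\dots,a_d$ remain linearly independent on $\Omega$, and a general $v\in\Lie V$ vanishes on a divisor of $\Omega$.

Let $H_1$ have the largest dimension among the proper closed subgroups of $R$ that contain $H$. The group $V$ acts non-trivially on $R/H_1$, by our choice of $R$. Its non-zero vector fields are all proportional over $\kk(\Omega)$. So $V$ acts faithfully on $R/H_1$, with general orbits of dimension one. As $\Omega\to R/H_1$ is smooth, a general $v$ also vanishes on a divisor of $R/H_1$.

Suppose that $H_1$ is reductive. Then the Killing form induces an invariant non-degenerate symmetric form on the tangent bundle of $R/H_1$. At a smooth point of the divisor, the linear part of $v$ is skew of rank at most one, hence zero. The kernel of the isotropy representation of $\Lie H_1$ is an ideal of $\Lie R$, so it acts trivially on $R/H_1$. Thus $v$ acts trivially, a contradiction.

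By the Borel--Tits theorem, $H_1$ is therefore a maximal parabolic subgroup, and our divisor is ample. A smooth projective variety carrying a non-zero vector field that vanishes on an ample prime divisor is a projective space \cite{MS}. So $R/H_1=\PP^h$.

A nilpotent element of $\mathfrak{sl}_{h+1}$ that vanishes on a divisor of $\PP^h$ has rank at most one. So $\Lie V$ becomes a linear space of matrices of rank at most one. Its non-zero elements have a common kernel or a common image. In the first case the general orbits would have dimension $d+1\geq2$. So the basis $\partial_z,a_1\partial_z,\dots,a_d\partial_z$ of $\Lie V$ maps to $p\otimes\varphi_0,\dots,p\otimes\varphi_d$, for a vector $p$ and independent linear forms $\varphi_i$. The stabilizers in $V$ of a general point of $\Omega$ and of its image in $\PP^h$ are hyperplanes, so they coincide. Hence $a_i=\varphi_i/\varphi_0$ on $\Omega$.

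A semisimple group acting transitively on $\PP^h$ acts through a simple factor $\SL_{h+1}$ or $\mathrm{Sp}_{h+1}$, up to isogeny \cite{Onishchik}. The second case is excluded, since $\mathfrak{sp}_{h+1}$ contains no plane of matrices of rank at most one. So the transformations $\varphi_i\mapsto\varphi_i+u_i\varphi_0$, $1\leq i\leq d$, lift to a subgroup $N\simeq\Ga^d$ of $R$, and the required identity holds on $\Omega$.

The group $N$ can be chosen to depend only on $V$ and on the conjugacy class of $R\to\PGL_{h+1}$. There are finitely many such classes. So one $N$ works on a dense set of orbits, hence on $X$.
\end{proof}

\subsection{The group attached to a system of quadrics}

Let $\Theta/\QQ$ be a curve of genus two, with a function $t$ of degree two. Let $\mathcal U\to\AA^1$ be a threefold with generic fiber $\mathrm R_{\kk(\Theta)/\kk(t)}(\PP^1)$. This is a model of an Umemura quadric fibration \cite{BFT}. Its generic fiber is rational. The group $\PGL_2$ acts diagonally on its general fibers $\PP^1\times\PP^1$, and the monodromy exchanges the two rulings.

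We view $\mathcal Y$ as the generic fiber of a variety over $\AA^2$, with coordinates $t_1,t_2$. For $l\geq0$, we set
\[
X=\big((\mathcal U\times\mathcal U)\times_{\AA^2}\mathcal Y\big)\times\AA^1_z\times\AA^l,
\qquad G=\PGL_2\times\PGL_2\times\Ga^{d+1}.
\]
Here $\Ga^{d+1}$ acts by $z\mapsto z+c_0+\sum c_ia_i$. The generic fiber of $X\to\AA^2$ is $K$-rational, so $X$ is rational. Let $B$ be a non-uniruled variety, on which $G$ acts trivially.

\begin{lemma}\label{lem:fixt}
Every connected algebraic group $G'\subset\Bir(B\times X)$ containing $G$ fixes $t_1$ and $t_2$.
\end{lemma}

\begin{proof}
We work on a smooth model with a regular action of $G'$. Let $S$ be the $i$-th factor $\PGL_2$, with a maximal torus $T_0$. The points $(0,\infty)$ and $(\infty,0)$ in the fibers of the $i$-th copy of $\mathcal U$ define one component $\Phi$ of the fixed locus of $T_0$. The set $S\cdot\Phi$ is dense, and $t_i|_\Phi$ factors through $\Theta$.

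The connected centralizer of $T_0$ in $G'$ preserves $\Phi$. A rational map from a connected algebraic group to $\Theta$ is constant. So at a general point of $\Phi$, the form $dt_i$ vanishes on the $T_0$-invariant part of $\Lie G'$. It vanishes on the other weight spaces because it is $T_0$-invariant. As $\Lie G'$ is $S$-stable, $dt_i$ vanishes on $\Lie G'$ at general points of $S\cdot\Phi$.
\end{proof}

\begin{proposition}\label{prop:bounded}
The group $G$ is bounded in $\Bir(B\times X)$ if and only if $q_1,\dots,q_r$ have a common non-trivial zero over $K$.
\end{proposition}

\begin{proof}
Let $G'\supset G$ be maximal. By Lemmas \ref{lem:fixt} and \ref{lem:multiply}, $G'_\aff$ is reductive. Lemma \ref{lem:shears} gives a subgroup $N\simeq\Ga^d$ that translates $a$. It acts rationally on the generic fiber of $B\times X\to\AA^2$, in which $K$-points are dense. For a general $K$-point $x_0$, the map $u\mapsto(u-a(x_0))\cdot x_0$ induces a rational section of $\mathcal Y\to\AA^d_K$. By Lemma \ref{lem:family}, the $q_i$ have a common zero.

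Conversely, assume that they have one. By Lemma \ref{lem:family}, we may take $X=\mathcal U\times\mathcal U\times\PP^{d+1}\times\PP^{e+l}$, where $(a,z)$ are affine coordinates on $\PP^{d+1}$. Then
\[
G\subset G_1=\PGL_2\times\PGL_2\times\PGL_{d+2}\times\PGL_{e+l+1}.
\]
We claim that $R_u(G')=1$ for every connected algebraic group $G'\supset G_1$. Suppose not, and let $V$ be the center of $R_u(G')$. It fixes $t_1$ and $t_2$ by Lemma \ref{lem:fixt}, and it fixes $\kk(B)$ because $B$ is not uniruled. So for general $x$, the tangent space $T_x(Vx)$ is a non-zero subspace of $T_x(G_1x)$, stable under the stabilizer of $x$ in $G_1$.

As a module over this stabilizer, $T_x(G_1x)$ is a sum of pairwise non-isomorphic irreducible modules. These are the tangent spaces of the two projective spaces and the tangent lines of the four rulings. By monodromy, $T_x(Vx)$ contains both rulings of a copy of $\mathcal U$, or neither. Hence $T_x(Vx)=T_x(Sx)$, where $S$ is the product of some simple factors of $G_1$. As $S$ normalizes $V$, it preserves the affine space $Vx$ and acts on it by affine transformations. Being semisimple, it acts linearly for a suitable origin.

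An affine space contains no complete orbit of positive dimension. So $S=\PGL_2^h$ with $h\in\{1,2\}$, and $S$ has a representation of dimension $2h$ that is non-trivial on each factor. This is impossible, and the claim follows.

Thus each $G'_\aff$ is reductive, of rank at most $\dim(B\times X)$. The dimension of $G'/G'_\aff$ is at most that of the Albanese variety of $B$. So $\dim G'$ is bounded, and an overgroup of $G_1$ of the largest dimension is maximal.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thmA}]
(1): For type (II), this is Proposition \ref{prop:typeII}. Let $\dd$ be of type (I), and set $Q=Q_\dd$ and $\Sigma=\{\rho_{ia}\}$. By \eqref{eq:sum}, $M^+(\Sigma)=0$. For each pair $(i,a)$, some character of $Q$ takes the value $-1$ on $\rho_{ia}$ and non-negative values on the other $\rho_{jb}$. It comes from $\GL_{n_i}$ if $n_i\geq2$, and from a root of index $i$ if $n_i=1$. So the $\rho_{ia}$ are distinct, and each occurs in a $\Sigma$-field.

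By \eqref{eq:sum}, the weight of a $\Sigma$-field restricts on $Z$ to a root, or to a non-negative character, which must be $0$. The fields of the first kind generate the transformations of Definition \ref{def:admissible}. Those of the second kind are the root vectors of the $\GL_{n_i}$. Hence $G_\dd=G(\Sigma)$, which is maximal by Lemma \ref{lem:GSigma}.

In both types, $Q_\dd=(G_\dd)_\ant T$ has the same invariants as $G_\dd$. So $G_\dd$ is of toric type.

(2): Let $Q=G_\ant T$. If $G_\aff$ is reductive, Propositions \ref{prop:levi} and \ref{prop:typeII} conjugate $G$ to $G_\dd$, with $\dd$ of type (II).

Otherwise $Q$ has a dense orbit, by Lemma \ref{lem:multiply}. Take $\dd$ from Proposition \ref{prop:levi}. By Proposition \ref{prop:noplus}, $G=G(\Sigma)$ and $M^+(\Sigma)=0$. So $0$ is the only non-negative character of $Z$. If $n_j=1$, a weight vector with ray $\rho_{j1}$ gives a root of index $j$. Suppose that $\lambda$ and $-\lambda$ are roots, of indices $j$ and $i$. Then the fields $\lambda(y)x_{i1}\partial/\partial x_{j1}$ and $\lambda(y)^{-1}x_{j1}\partial/\partial x_{i1}$ lie in $\g$. Their weights are non-trivial on $Z$, so they lie in $\Lie R_u(G)$. But their bracket is a non-zero element of $\Lie T$, a contradiction. So $\dd$ is of type (I), and $G=G_\dd$.

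For uniqueness, let $\dd$ be admissible. No two roots are opposite, so the roots of a Levi subgroup of $(G_\dd)_\aff$ are exactly those of the $\GL_{n_i}$. The rays of $G_\dd$ are exactly the $\rho_{ia}$. Hence Proposition \ref{prop:levi} recovers $\dd$ from the conjugacy class of $G_\dd$.

(3): By Proposition \ref{prop:solvable}, a solvable maximal $G$ equals $G_\ant T$. It has no rays, so $s=0$. Conversely, $s=0$ gives $G_\dd=Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply the construction of Section \ref{sec:undec} to the systems of Lemma \ref{lem:H10}. The group $G$ and the dimension $n_0+l$ of $X$ do not depend on $c$. A birational map $X\dashrightarrow\PP^{n_0+l}$ over $\QQ$ is computed from a fixed parametrization of $\mathcal U$, and by solving each equation $F_i=0$ for the coefficient of a fixed minor. Let $G_c$ be the conjugate of $G$ by this map. We conclude by Proposition \ref{prop:bounded}.
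\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $A$ be the abelian variety and $G=\Autz(\PP(\E))$. We recall the structure of $\PP(\E)$; see \cite{Brion}. As $\E$ is semi-homogeneous and simple, $G\to A$ is surjective with finite kernel $\Gamma$. So $G$ is an abelian variety and $\PP(\E)=G\times^\Gamma\PP(W)$, where $\Gamma\subset\PGL(W)$ is commutative and irreducible. Therefore $\Gamma=\prod_i(\ZZ/r_i)^2$ with $r=\prod_i r_i$, and $W$ is the tensor product of the standard representations of the corresponding Heisenberg groups.

Suppose that $r$ is a prime power and that $G\subsetneq G'$. As $\dim G'/G'_\aff\leq\dim A$, the group $G'$ contains a subgroup $\Ga$ or $\Gm$. This subgroup commutes with $G\subset G'_\ant$ and preserves the fibers over $A$. So it acts rationally and non-trivially on $\PP(W)$, commuting with $\Gamma$.

We twist by the $\Gamma$-torsor over $\kk(u_i,v_i)_i$ obtained by taking $r_i$-th roots of independent variables $u_i,v_i$. Then $\PP(W)$ becomes the Severi--Brauer variety $S$ of a tensor product of generic symbol algebras. This is a division algebra of degree $r$. The action of $\Ga$ or $\Gm$ descends to $S$, so $S$ is birational to some $S'\times\PP^1$. Projecting onto a general section gives a non-dominant rational self-map of $S$. But every rational self-map of the Severi--Brauer variety of a division algebra of prime power degree is dominant \cite{Karpenko}. So $G$ is maximal.

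Suppose that $r$ is not a prime power. Then $\Gamma=\Gamma_1\times\Gamma_2$ and $W=W_1\otimes W_2$, where the dimensions $1<d_1<d_2$ of $W_1$ and $W_2$ are coprime. The following argument is an equivariant form of a known decomposition of Severi--Brauer varieties; compare \cite{Florence}. The space $\PP(W)$ is $\Gamma$-birational to $\PP(W_1\otimes\mathcal S)$, where $\mathcal S$ is the tautological bundle on $\mathrm{Gr}(d_1,W_2)$. Choose $h$ such that $d_2$ divides $1+hd_1$. Then $\mathcal S\otimes(\det\mathcal S)^h$ is $\Gamma_2$-linearized. As $\Gamma_2$ acts faithfully on the Grassmannian, this bundle has an invariant rational frame by Hilbert's Theorem 90. So $\PP(W)$ is $\Gamma$-birational to $\mathrm{Gr}(d_1,W_2)\times\PP(W_1\otimes\kk^{d_1})$. Hence $G\subsetneq G\times\PGL_{d_1}\subset\Bir(\PP(\E))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
We use the automorphism groups of ruled surfaces, recalled in \cite[Sections 2 and 6]{Fong23}. Write $X=(\PP^1)^s\times Y$, where $Y$ is the fiber product of the non-trivial bundles. By Blanchard's lemma, $\Autz(X)=\PGL_2^s\times Z$. Here $Z$ is the neutral component of the fiber product, over $\Autz(C)$, of the automorphism groups of the factors of $Y$. It is commutative. Adding pairs $(n_i,\nu_i)=(2,0)$ to a datum preserves admissibility. So by Theorem \ref{thmA}, $\Autz(X)$ is maximal if and only if $(Z,Y)$ is an admissible datum.

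If $a\geq1$, then $Z$ is not semi-abelian, so only type (I) is possible. This requires a dense orbit, that is $b=0$. It also requires that $Z$ be anti-affine, which means that $a=1$ and the $D_i$ are linearly independent.

If $a=0$, then $Z$ is semi-abelian, and admissibility means type (II). For $b=0$, the characters of $Z$ are the vectors $(c_i)$ with $\sum c_iD_i=0$, which gives (1). For $b\geq1$, the abelian quotient of $Z$ is $\Autz(\AAA_1)$, which maps to $C$ by multiplication by two. The characters of $Z$ are then the vectors $(c_i)$ with $2\sum c_iD_i=0$. If $b=1$, this abelian quotient is maximal in $\Bir(\AAA_1)$ by Theorem \ref{thmC}, which gives (2).

Finally, let $b\geq2$. With the notation of the previous proof, $\AAA_1=G\times^\Gamma\PP(W)$ with $\dim W=2$. The bundle $W\otimes\O(1)$ on $\PP(W)$ is $\Gamma$-linearized, so it has an invariant rational frame. Hence $\AAA_1\times_C\AAA_1$ is $G$-birational to $\AAA_1\times\PP^1$, with trivial action on $\PP^1$. So $G$ is not maximal in $\Bir(Y/T_Z)$.
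\end{proof}

\begin{remark}
The last paragraph conjugates $\Autz(\AAA_1\times_C\AAA_1)$ into $\Autz(\AAA_1)\times\PGL_2$, by a birational map over $\AAA_1$. This threefold should therefore be removed from the lists in \cite{Fong23} and \cite[Theorem C]{FZ}.
\end{remark}

\end{document}
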